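# Stochastic convolutions: the exact condition for continuity, and Gaussian tails in UMD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $C_0$-semigroups on a Hilbert space, or on any 2-smooth Banach space, for which all stochastic convolutions have continuous paths. They are exactly those that are quasi-contractive for some equivalent 2-smooth norm. For every other semigroup, some stochastic convolution is almost surely unbounded. For analytic semigroups on Hilbert spaces, the criterion lies strictly between the known functional calculus conditions.

We also prove that the decoupling constants of a UMD space are bounded uniformly in $p\ge1$, solving a problem of Cox and Veraar. This gives the Burkholder–Davis–Gundy inequality with constant $O(\sqrt p)$ in every UMD space, and the Gaussian tail estimate asked for by Veraar and Weis.

## 1. Introduction

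Let $S$ be a $C_0$-semigroup with generator $-A$ on a real or complex Banach space $X$, and let $W_H$ be a cylindrical Brownian motion on a Hilbert space $H$. The stochastic convolution of a predictable process $G$ is
$$S\diamond G(t)=\int_0^tS(t-s)G(s)\,dW_H(s).$$
For $H=\mathbb R$ we write $W$ and $g$ instead of $W_H$ and $G$.

A norm is *2-smooth*, with constant $\kappa$, if
$$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+2\kappa^2\|y\|^2\qquad(x,y\in X).$$
Hilbert spaces and $L^q$, $2\le q<\infty$, are 2-smooth, and UMD spaces of type 2 have an equivalent 2-smooth norm. In such spaces $S\diamond G(t)$ is defined whenever $G\in L^2(0,T;\gamma(H,X))$ almost surely. The basic question is whether it has a continuous version satisfying
$$\Big\|\sup_{0\le t\le T}\|S\diamond G(t)\|\Big\|_{p}\le C\,\|G\|_{L^p(\Omega;L^2(0,T;\gamma(H,X)))}.\tag{1}$$
When no continuous version is known, suprema are taken over rational times.

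### Previous results on continuity

- **Contractions.** The answer is positive for contraction semigroups. This is due to Kotelenez [Ko] in Hilbert spaces, to Brzeźniak and Peszat [BP] in spaces with a $C^2$ norm, and to van Neerven and Zhu [NZ] in 2-smooth spaces. Van Neerven and Veraar [NV22] obtained $C=O(\sqrt p)$.
- **Functional calculus.** Veraar and Weis [VW] and Seidler [Se] gave a positive answer when $A$ has a bounded $H^\infty$-calculus of angle $<\pi/2$.
- **Arbitrary semigroups.** Continuity holds if $G$ is $L^q$ in time for some $q>2$, by the factorization method [DKZ, Br].
- **Counterexamples.** Veraar and van Winden [VvW] recently showed that (1) can fail on a Hilbert space, even for analytic $S$. They deduced that paths can be unbounded with positive probability. They also proved continuity for integrands with a deterministic $L^2$ envelope.

The paper [VvW] contains a necessary condition as well. For exponentially stable analytic semigroups on Hilbert spaces, it is the lower square function estimate
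$$\|x\|^2\le C\int_0^\infty\|A^{1/2}S(t)x\|^2\,dt.\tag{2}$$
To my knowledge, no necessary and sufficient condition was known, even in that class.

### The characterization

**Theorem 1.** *Let $S$ be a $C_0$-semigroup on a 2-smooth Banach space $X$. Fix a real Brownian motion $W$ on any filtered probability space. The following are equivalent.*

*(a) There are an equivalent 2-smooth norm $|\cdot|$ on $X$ and $\omega\in\mathbb R$ such that $|S(t)x|\le e^{\omega t}|x|$ for all $t\ge0$ and $x\in X$.*

*(b) For every $W_H$, every $T<\infty$ and every predictable $G$ with paths in $L^2(0,T;\gamma(H,X))$, the process $S\diamond G$ has a continuous version. Moreover, (1) holds for all $0<p<\infty$, with $C=O(\sqrt p)$ as $p\to\infty$.*

*(c) For every predictable $g$ with $\int_0^1\|g\|^2dt\le1$ almost surely,*
$$\mathbb P\Big(\sup_{t\le1}\|S\diamond g(t)\|<\infty\Big)>0.$$

*In that case, (a) holds for every $\omega$ larger than the growth bound of $S$. Inequality (1) holds with $T=\infty$, for some or all $p$, if and only if (a) holds with $\omega=0$.*

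Continuity alone, and (1) for a single $p$, both lie between (b) and (c), so each is equivalent to (a). Renorming was used in [VW, §3] as an alternative route to one sufficient condition. Theorem 1 shows that this route is available whenever the conclusion is true.

Even on a Hilbert space, non-Hilbertian norms are needed, and neither functional calculus condition is the right one.

**Theorem 2.** *There are exponentially stable analytic semigroups $S_1,S_2$ on separable Hilbert spaces, with generators $-A_1,-A_2$, such that:*

*(i) $S_1$ satisfies the conditions of Theorem 1. However, $A_1+w$ has no bounded $H^\infty$-calculus for any $w\ge0$, and $S_1$ is not quasi-contractive for any equivalent Hilbert norm.*

*(ii) $S_2$ satisfies (2) but not the conditions of Theorem 1.*

The method also locates the integrability needed for arbitrary semigroups. Put
$$I_\beta(G)=\int_0^1\|G(t)\|^2\log^\beta(e+\|G(t)\|)\,dt,$$
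with norms taken in $\gamma(H,X)$.

**Theorem 3.** *If $\beta>1$ and $I_\beta(G)<\infty$ almost surely, then $S\diamond G$ has a continuous version on $[0,1]$ for every $C_0$-semigroup on a 2-smooth space. If $0\le\beta<1$, there are an analytic semigroup on a Hilbert space and a predictable $g$ with $I_\beta(g)\le1$ such that $S\diamond g$ is almost surely unbounded on $[0,1]$.*

We do not decide the case $\beta=1$.

### Decoupling and Gaussian tails

Let $d_1,\dots,d_N$ be $X$-valued and adapted to $(\mathcal F_n)_{n=0}^N$. Let $\mu_n$ be the conditional law of $d_n$ given $\mathcal F_{n-1}$. A *decoupled tangent sequence* $(\tilde d_n)$ has conditional law $\mu=\mu_1\otimes\dots\otimes\mu_N$ given $\mathcal F_N$. Write $f_n,\tilde f_n$ for the partial sums, and $f^*=\max_n\|f_n\|$, with the same notation for other sequences. Let $D_p(X)$ be the least constant such that
$$\|f_N\|_p\le D_p(X)\|\tilde f_N\|_p$$
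for all adapted $L^p$-sequences on all filtered probability spaces.

Cox and Veraar [CV, Theorem 4.1 and Corollary 4.4] showed that finiteness of $D_p(X)$ does not depend on $p\in(0,\infty)$, and that it holds in UMD spaces. It also holds in $L^1$. Hitczenko [Hi] proved that $\sup_{p\ge1}D_p(\mathbb R)<\infty$. Cox and Veraar extended this to Hilbert spaces and posed the general case as an open problem. Their general bound is $O(p)$.

**Theorem 4.** *For every Banach space $X$ and every $1\le p<\infty$,*
$$\|f^*\|_p\le1536\,D_1(X)\,\|\tilde f^*\|_p\qquad\text{and}\qquad D_p(X)\le6145\,D_1(X).$$

In a UMD space the paths of a stochastically integrable process $G$ define $\gamma$-radonifying operators $L^2(\mathbb R_+;H)\to X$; see [NVW]. Let the random variables $\|G\|_\gamma$ and $\|G\|_{\rm op}$ be their $\gamma$-norm and operator norm. Then $\|G\|_{\rm op}\le\|G\|_\gamma$.

**Corollary 5.** *Let $X$ be a UMD space and $2\le p<\infty$.*

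*(i) With an absolute constant $C$,*
$$\Big\|\sup_{t\ge0}\Big\|\int_0^tG\,dW_H\Big\|\Big\|_p\le C\,D_1(X)\Big(\big\|\|G\|_\gamma\big\|_p+\sqrt p\,\big\|\|G\|_{\rm op}\big\|_p\Big).$$

*(ii) Suppose that $X$ has Pisier's property $(\alpha)$, and that $A$ is injective with a bounded $H^\infty$-calculus of angle $<\pi/2$. Then there is $K=K(A,X)$ such that*
$$\Big\|\sup_{t\ge0}\|S\diamond G(t)\|\Big\|_p\le K\sqrt p\,\big\|\|G\|_\gamma\big\|_p.$$
*If $\|G\|_\gamma\le\sigma$ almost surely, then for all $r>0$,*
$$\mathbb P\Big(\sup_{t\ge0}\|S\diamond G(t)\|\ge r\Big)\le2\exp\Big(-\frac{r^2}{4eK^2\sigma^2}\Big).$$

This answers the question at the end of [VW, §4], where only the order $p$ was available. The order $\sqrt p$ is optimal already for $X=\mathbb R$. The $\sqrt p$ bounds in [Se, NV22] require a 2-smooth space and the stronger norm of $L^2(\mathbb R_+;\gamma(H,X))$.

### Methods

The norm in Theorem 1 is the value function of a discrete control problem, as in Pisier's martingale renorming theorem [Pi]. The added move is to run the semigroup for a time that depends on the last coin toss.

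For Theorem 4 we condition on the bad event and estimate relative entropy, an idea from Marton's approach to concentration [Ma]. The key observation is that $L^1$-decoupling can be applied *under the conditioned measure*. Both proofs use Burkholder's good-$\lambda$ method [Bu], the second in the form used in [Hi, CV].

Below, $C$ and $c$ are positive constants that may change from line to line.

## 2. Proof of Theorem 1

We use [NV22, Theorem 4.1]: for a $C_0$-contraction semigroup on a space that is 2-smooth with constant $\kappa$, the process $S\diamond G$ has a continuous version, and (1) holds with a constant depending only on $p$ and $\kappa$. For $p\ge2$ one can take $10\kappa\sqrt p$.

Applied to $e^{-\omega t}S(t)$ on $(X,|\cdot|)$, this proves (a)⇒(b). When $\omega=0$ it gives (1) with $T=\infty$. The implication (b)⇒(c) is trivial. We now prove (c)⇒(a).

### 2.1. Strategies

Let $\varepsilon_1,\varepsilon_2,\dots$ be independent symmetric signs. A *strategy* of length $N\ge0$ consists of functions
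$$y_k=y_k(\varepsilon_1,\dots,\varepsilon_{k-1})\in X,\qquad h_k=h_k(\varepsilon_1,\dots,\varepsilon_k)\ge0\qquad(1\le k\le N).$$
Note that $h_k$ may depend on $\varepsilon_k$. Put
$$t_k=h_1+\dots+h_k,\qquad V_k^2=\sum_{j\le k}\|y_j\|^2,\qquad V=V_N.$$
The *duration* is the largest value of $t_N$. The *trajectory* is defined by $Z_0=0$ and
$$Z_k=S(h_k)(Z_{k-1}+\varepsilon_ky_k)=\sum_{j\le k}\varepsilon_jS(t_k-t_{j-1})y_j.$$

Strategies can be simulated by short pulses of Brownian noise.

**Lemma 6.** *Consider a strategy of length $N\ge1$ and duration at most $a$, and let $0<\delta\le a/N$. There are a finite set $F\subset[0,2a]$ and a process $g$, predictable for the filtration of $W$, with the following properties. The process $g$ equals $\delta^{-1/2}y_k$ on the $k$-th of $N$ disjoint random intervals of length $\delta$ in $[0,2a]$, and vanishes elsewhere. For all $K>0$,*
$$\mathbb P\Big(\max_{t\in F}\|S\diamond g(t)\|>K/3\Big)\ge c_0\,\mathbb P(\|Z_N\|>K)-\frac{CN\varrho}{K}.$$
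*Here $\varrho$ is the supremum of $\|S(r)y-y\|$ over $r\le N\delta$ and the finitely many values $y$ of the $y_k$. The constant $c_0>0$ is absolute, and $C$ depends only on $X$ and $\sup_{t\le2a}\|S(t)\|$.*

*Proof.* Set $s_0=0$ and, recursively,
$$\gamma_k=\delta^{-1/2}\big(W(s_{k-1}+\delta)-W(s_{k-1})\big),\qquad\varepsilon_k=\operatorname{sgn}\gamma_k,\qquad s_k=s_{k-1}+\delta+h_k.$$
The $s_k$ are stopping times with finitely many values. Hence the $\gamma_k$ are independent standard Gaussians, and their moduli are independent of their signs. Let
$$g=\delta^{-1/2}\sum_k\mathbf 1_{(s_{k-1},s_{k-1}+\delta]}\,y_k,$$
and let $F$ be the range of $s_N$.

The process $g$ is a finite sum of terms $\mathbf 1_E\mathbf 1_{(u,u+\delta]}y$, with $u,y$ deterministic and $E$ known at time $u$. Therefore
$$S\diamond g(s_N)=\sum_kS\big(t_N-t_{k-1}+(N-k)\delta\big)\xi_k,$$
where
$$\xi_k=\delta^{-1/2}\int_{s_{k-1}}^{s_{k-1}+\delta}S(s_{k-1}+\delta-s)y_k\,dW(s).$$
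We have $\mathbb E\|\xi_k-\gamma_ky_k\|\le C\varrho$ and $\|S((N-k)\delta)y_k-y_k\|\le\varrho$. Consequently
$$\mathbb E\|S\diamond g(s_N)-Y\|\le CN\varrho,\qquad\text{where }Y=\sum_k|\gamma_k|\,\varepsilon_kS(t_N-t_{k-1})y_k.\tag{3}$$

Condition on the signs, and apply to $Y$ a real-linear functional of norm one that norms $Z_N$. The result is $\Sigma=\sum_kb_k|\gamma_k|$, with real constants $b_k$ of sum $\|Z_N\|$. Thus $\|\Sigma\|_2\ge\mathbb E\Sigma=\sqrt{2/\pi}\,\|Z_N\|$. Expanding the fourth moment of $\Sigma-\mathbb E\Sigma$ gives $\|\Sigma\|_4\le C\|\Sigma\|_2$ with an absolute constant. By the Paley–Zygmund inequality, $|\Sigma|\ge\frac12\|\Sigma\|_2\ge\frac38\|Z_N\|$ with conditional probability at least $c_0$.

Hence $\mathbb P(\|Y\|>3K/8)\ge c_0\mathbb P(\|Z_N\|>K)$. Combine this with (3) and Markov's inequality. ∎

For a fixed strategy, $\varrho\to0$ as $\delta\to0$.

**Lemma 7.** *Let $g_n$ be scalar multiples of processes from Lemma 6, with parameters $a_n,F_n$. Assume $\sum_n2a_n\le1$ and $\sum_n\operatorname{ess\,sup}\int\|g_n\|^2dt\le1$. Suppose that*
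$$\mathbb P\Big(\max_{t\in F_n}\|S\diamond g_n(t)\|>K_n\Big)\ge c>0,\qquad K_n\to\infty.$$
*Place the $g_n$ on consecutive intervals of lengths $2a_n$, building each from the increments of $W$ on its own interval. Then their sum $g$ satisfies $\sup_{t\le1}\|S\diamond g(t)\|=\infty$ almost surely.*

*Proof.* Let $u_n$ be the left endpoint of the $n$-th interval. For $t$ in that interval, the translated process satisfies
$$S\diamond g_n(t)=S\diamond g(t)-S(t-u_n)\big(S\diamond g(u_n)\big).$$
The translated events in the hypothesis are independent, so almost surely infinitely many occur. Thus $S\diamond g$ is almost surely unbounded on a fixed countable set. It is continuous in $L^2(\Omega;X)$ by dominated convergence. Its norm at any fixed time is therefore almost surely at most its supremum over rational times. ∎

### 2.2. Construction of the norm

Assume (c). Put $M=\sup_{t\le1}\|S(t)\|$ and $\eta=\frac12(2M+1)^{-2}$.

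**Step 1: a weak estimate.** *There are $a\in(0,1]$ and $K\ge1$ such that*
$$\mathbb P(\|Z_N\|>K)\le\eta\quad\text{for all strategies with duration}\le a\text{ and }V\le1.\tag{4}$$

Otherwise, for each $n\geq 1$ there is a strategy with duration at most $2^{-n-1}$, with $V\le1$, and with $\mathbb P(\|Z_N\|>3\cdot4^n)>\eta$. Apply Lemma 6 with $\delta$ small, and multiply the resulting process by $2^{-n}$. Lemma 7 applies with $K_n=2^n$ and $c=c_0\eta/2$, contradicting (c).

**Step 2: an $L^2$ estimate.** *For all strategies with duration at most $a$,*
$$\mathbb E(Z^*)^2\le C_0\,\mathbb EV^2,\qquad C_0=K^2/\eta.\tag{5}$$

A strategy can be stopped at a stopping time by setting all later $y_k,h_k$ equal to zero. By stopping and scaling, (4) gives $\mathbb P(Z^*>\lambda)\le\eta$ whenever the duration is at most $a$ and $V\le\lambda/K$.

Now take any strategy of duration at most $a$. Let $\sigma$ be the first $k$ with $\|Z_k\|>\lambda$. For $k\ge\sigma$ put
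$$Z'_k=\sum_{\sigma<j\le k}\varepsilon_jS(t_k-t_{j-1})y_j\mathbf 1_{\{V_j\le\lambda/K\}}.$$
Given the signs up to $\sigma$, this is the trajectory of a strategy to which the preceding bound applies. On $\{V\le\lambda/K\}$ we have, for $k\ge\sigma$,
$$Z_k=S(t_k-t_{\sigma-1})(Z_{\sigma-1}+\varepsilon_\sigma y_\sigma)+Z_k',$$
and the first term has norm at most $2M\lambda$. Therefore
$$\mathbb P\big(Z^*>(2M+1)\lambda\big)\le\eta\,\mathbb P(Z^*>\lambda)+\mathbb P(KV>\lambda).$$
Integrating against $2\lambda\,d\lambda$ gives $2\eta\,\mathbb E(Z^*)^2\le\eta\,\mathbb E(Z^*)^2+K^2\mathbb EV^2$. All terms are finite, so (5) follows.

**Step 3: arbitrary duration.** Let $\omega$ exceed the growth bound, and put $S_\omega(t)=e^{-\omega t}S(t)$. Then $\|S_\omega(t)\|\le M_1e^{-bt}$ for some $M_1$ and $b>0$. Write $Z^\omega$ for trajectories formed with $S_\omega$. *There is $C_1$ such that, for all strategies,*
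$$\mathbb E\|Z_N^\omega\|^2\le C_1\mathbb EV^2.\tag{6}$$

For $j\ge0$, let $\theta_k^j$ be the point of $[ja,(j+1)a]$ nearest to $t_k$. Put
$$y_k^j=\mathbf 1_{\{ja\le t_{k-1}<(j+1)a\}}\,y_k,\qquad Y_j=\sum_k\varepsilon_kS_\omega(\theta_N^j-\theta_{k-1}^j)y_k^j.$$
The vectors $e^{\omega(\theta_{k-1}^j-ja)}y_k^j$ and the waiting times $\theta_k^j-\theta_{k-1}^j$ form a strategy of duration at most $a$. Its $S$-trajectory ends at $e^{\omega(\theta_N^j-ja)}Y_j$. By (5),
$$\sum_j\mathbb E\|Y_j\|^2\le e^{2|\omega|a}C_0\,\mathbb EV^2.$$
With $J=\lfloor t_N/a\rfloor$, we have
$$Z_N^\omega=\sum_{j\le J}S_\omega(t_N-\theta_N^j)Y_j,\qquad t_N-\theta_N^j\ge(J-j-1)a.$$
By Cauchy–Schwarz, $\|Z_N^\omega\|^2\le M_1^2\big(\sum_{i\ge-1}e^{-2abi}\big)\sum_j\|Y_j\|^2$. This proves (6).

**Step 4: the value function.** This step uses only (6) and the bound $\|S_\omega(t)\|\le M_1$. Define
$$B(x)=\sup\ \mathbb E\Big[\|S_\omega(t_N)x+Z_N^\omega\|^2-2C_1V^2\Big],$$
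where the supremum runs over all strategies. The vector inside the norm is the endpoint of the trajectory started at $x$. The empty strategy and (6) give
$$\|x\|^2\le B(x)\le2M_1^2\|x\|^2.$$
The function $B$ is convex, being a supremum of convex functions. Scaling the $y_k$ shows that $B(\lambda x)=|\lambda|^2B(x)$. Hence $|x|=B(x)^{1/2}$ is the Minkowski functional of the convex balanced set $\{B\le1\}$, and it is an equivalent norm.

Take two strategies $\pi_+,\pi_-$, padded with zero steps to have equal length. Consider the strategy that first plays $y_1=y$, $h_1=h$ and then follows $\pi_{\varepsilon_1}$. Taking suprema over $\pi_\pm$ gives
$$\tfrac12B\big(S_\omega(h)(x+y)\big)+\tfrac12B\big(S_\omega(h)(x-y)\big)\le B(x)+2C_1\|y\|^2.$$
With $y=0$ this says $|S_\omega(h)x|\le|x|$. With $h=0$ it gives
$$|x+y|^2+|x-y|^2\le2|x|^2+4C_1|y|^2.$$
This proves (a) for every $\omega$ above the growth bound.

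**The half-line.** Suppose (1) holds for $W$ with $T=\infty$ and some $p$. For $g=\delta^{-1/2}\mathbf 1_{(0,\delta]}x$ and $t>0$, the variable $S\diamond g(t)$ converges in law to $\gamma_1S(t)x$ as $\delta\to0$. Hence $S$ is bounded.

Lemma 6 with $\delta\to0$ and Markov's inequality give $c_0\mathbb P(\|Z_N\|>K)\le(3C/K)^p$ for all strategies with $V\le1$, whatever their duration. Step 2, with $M=\sup_{t\ge0}\|S(t)\|$, now gives (6) for $\omega=0$. Step 4 gives (a) with $\omega=0$. ∎

## 3. Proof of Theorem 2

We use a standard construction [Ha, §9.1]. Let $(e_n)_{n\ge0}$ be a Schauder basis, with partial sum projections $P_n$. By Abel summation, the multiplier $e_n\mapsto\phi(n)e_n$ has norm at most $C(\sup|\phi|+\operatorname{Var}\phi)$. If $0<\lambda_n\uparrow\infty$, then $S(t)e_n=e^{-\lambda_nt}e_n$ defines an exponentially stable analytic semigroup, and $Ae_n=\lambda_ne_n$.

### 3.1. A conditional basis

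Let $\mathcal D$ be the family of dyadic intervals $[m2^j,(m+1)2^j)\cap\mathbb N_0$, with $m,j\ge0$. Put $\chi_J=|J|^{-1/2}\mathbf 1_J$. Let $X_1$ be the space of complex sequences
$$f=\sum_{J\in\mathcal D}c_J\chi_J,\qquad c\in\ell^2(\mathcal D),$$
normed by the least possible value of $\|c\|_2$. The series converges pointwise, and $|f(n)|\le\sqrt2\|c\|_2$. Thus $X_1$ is a quotient of $\ell^2(\mathcal D)$, hence a Hilbert space, and finitely supported sequences are dense in it. Using only singletons gives $\|f\|_{X_1}\le\|f\|_{\ell^2}$.

If $|J|=2^L$, averaging the $L+1$ partitions of $J$ into dyadic intervals of equal length gives
$$\|\mathbf 1_J\|_{X_1}^2\le\frac{2^L}{L+1}.\tag{7}$$

For a scalar sequence $\phi$, let
$$[\phi]_4=\sup_{n_0<\dots<n_r}\Big(\sum_i|\phi(n_i)-\phi(n_{i-1})|^4\Big)^{1/4},\qquad\|\phi\|_v=\sup|\phi|+[\phi]_4.$$

**Lemma 8.** *For any finite family of functions $\phi_J:J\to\mathbb C$,*
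$$\Big\|\sum_J\phi_J\chi_J\Big\|_{X_1}\le7\Big(\sum_J\|\phi_J\|_v^2\Big)^{1/2}.$$

*Proof.* Put $b_{J,J}=\phi_J(\min J)$. For dyadic $I\subsetneq J$ with parent $\hat I$, put $b_{J,I}=\phi_J(\min I)-\phi_J(\min\hat I)$. By telescoping,
$$\phi_J\chi_J=\sum_{l\ge0}2^{-l/2}\sum_{I\subset J,\ |I|=2^{-l}|J|}b_{J,I}\chi_I.$$
For fixed $J$ and $l\ge1$, the nonzero $b_{J,I}$ are at most $2^l$ increments of $\phi_J$ over disjoint intervals. By Cauchy–Schwarz, $\sum_I|b_{J,I}|^2\le2^{l/2}\|\phi_J\|_v^2$, and this also holds for $l=0$.

For fixed $l$, the interval $I$ determines $J$. So the level-$l$ part of the whole sum has norm at most $2^{-l/4}(\sum_J\|\phi_J\|_v^2)^{1/2}$. Finally, $\sum_l2^{-l/4}<7$. ∎

Taking $\phi_J=c_J\mathbf 1_{[0,n]}$ shows that the unit vectors $(e_n)$ form a Schauder basis of $X_1$.

### 3.2. Proof of (i)

Let $A_1e_n=2^ne_n$ on $X_1$. Given a strategy, write $y_k=\sum_Jc_{k,J}\chi_J$ with the coefficients of least norm. Then $m_k^J=\sum_{j\le k}\varepsilon_jc_{j,J}$ is a scalar martingale for each $J$. We have $Z_N=\sum_J\phi_J\chi_J$, with convergence in $X_1$, where
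$$\phi_J(n)=\sum_ke^{-2^n(t_N-t_{k-1})}\varepsilon_kc_{k,J}=\int_0^\infty\big(m_N^J-m^J_{k(n,r)}\big)e^{-r}\,dr.$$
Here $k(n,r)$ is the number of $k\le N$ with $2^n(t_N-t_{k-1})\ge r$. These $k$ form an initial segment, and $k(n,r)$ is nondecreasing in $n$. Hence $\|\phi_J\|_v\le2[m^J]_4$.

Lépingle's inequality [Le] states that $\mathbb E[m]_4^2\le C\,\mathbb E|m_N|^2$ for scalar martingales. With Lemma 8 it gives
$$\mathbb E\|Z_N\|^2\le C\sum_J\mathbb E|m_N^J|^2=C\,\mathbb EV^2.$$
By Step 4 of §2.2, $S_1$ is contractive for an equivalent 2-smooth norm.

Suppose that $A_1+w$ had a bounded $H^\infty$-calculus. Then the multipliers $(2^n+w)^{is}$ would be bounded, locally uniformly in $s\in\mathbb R$. The sequence $(1+w2^{-n})^{-is}$ has variation at most $|s|\log(1+w)$. So the multipliers $e^{in\theta}$, $0\le\theta\le2\pi$, would be uniformly bounded. Averaging squared norms over $\theta$ would give
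$$\tfrac12\|f\|_{\ell^2}^2\le\sum_n|f(n)|^2\|e_n\|_{X_1}^2\le C\|f\|_{X_1}^2$$
for finitely supported $f$, contradicting (7).

Injective m-accretive operators on Hilbert spaces have a bounded $H^\infty$-calculus [Ha, §7.1]. Therefore $S_1$ is not quasi-contractive for any equivalent Hilbert norm. ∎

### 3.3. Proof of (ii)

For finitely supported $a$, put $a(J)=\sum_{n\in J}a_n$ and
$$\|a\|_*^2=\sum_{J\in\mathcal D}|J|^{-1}|a(J)|^2.$$
Then $\|a\|_*$ is the norm of $a$ as a functional on $X_1$. So truncations to initial segments are uniformly bounded for $\|\cdot\|_*$. Direct computation gives $\|\mathbf 1_J\|_*^2=(L+2)2^L$ when $|J|=2^L$. In particular, $\|a\|_*\le\sqrt2\|a\|_{\ell^1}$.

For $k\ge0$, let $L_k=2^k$ and $J_k=[2^{L_k},2^{L_k+1})\cap\mathbb N_0$. Define
$$u_k=\frac{\mathbf 1_{J_k}}{\|\mathbf 1_{J_k}\|_{X_1}},\qquad\psi_k(f)=\frac{\|\mathbf 1_{J_k}\|_{X_1}}{|J_k|}\sum_{n\in J_k}f(n).$$
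Then $\psi_k(u_j)=\delta_{jk}$. By (7) and the formula for $\|\mathbf 1_J\|_*$,
$$|\psi_k(f)|\le\sqrt2\|f\|_{X_1},\qquad|\psi_k(f)|\le2^{-k/2}\|f\|_{\ell^2}.\tag{8}$$

Let $X_2$ be the completion of the finitely supported sequences in the Hilbert norm
$$\|f\|_{X_2}^2=\|f\|_{X_1}^2+\|(\psi_k(f))_k\|_*^2.$$
The sequence $(\psi_k(P_nf))_k$ is a truncation of $(\psi_k(f))_k$, plus at most one further coordinate of modulus at most $\sqrt2\|P_nf\|_{X_1}$. Hence $(e_n)$ is a Schauder basis of $X_2$. Using (8) and the formula for $\|\mathbf 1_J\|_*$, we get
$$\|f\|_{X_2}\le C\|f\|_{\ell^2},\qquad\|u_k\|_{X_2}^2=3,\qquad\Big\|\sum_{k<2^L}u_k\Big\|_{X_2}^2\ge(L+2)2^L.\tag{9}$$

Let $A_2e_n=\lambda_ne_n$, with $\lambda_n=2^{n^2}$. The intervals $[1/\lambda_n,2/\lambda_n)$ are disjoint, and $|f(n)|\le\sqrt2\|f\|_{X_2}$. Therefore
$$\int_0^\infty\|A_2^{1/2}S_2(t)f\|_{X_2}^2dt\ge\frac12\sum_n|f(n)|^2\int_1^2e^{-2s}ds\ge c\|f\|_{X_2}^2,$$
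which is (2).

Suppose $S_2$ were quasi-contractive for an equivalent 2-smooth norm $|\cdot|$. For $\tau_n=2^{-n^2-n}$ we have $\lambda_n\tau_n=2^{-n}$ and $\lambda_{n+1}\tau_n=2^{n+1}$. The multiplier bound gives $\|S_2(\tau_n)-P_n\|\le C2^{-n}$, and so $|P_n|\le1+C2^{-n}$.

Put $x_k=u_0+\dots+u_k$. For $n=\max J_k\ge k$ we have $P_n(x_k-u_{k+1})=x_k$. Hence $|x_k-u_{k+1}|^2\ge(1-C2^{-k})|x_k|^2$. By 2-smoothness,
$$|x_{k+1}|^2\le2|x_k|^2+2\kappa^2|u_{k+1}|^2-|x_k-u_{k+1}|^2\le(1+C2^{-k})|x_k|^2+C.$$
Thus $|x_k|^2=O(k)$, contradicting (9). ∎

## 4. Proof of Theorem 3

**The case $\beta>1$.** We use two known estimates, valid for every $C_0$-semigroup on a 2-smooth space.

- For fixed $t\le1$ and $p\ge2$, Seidler's inequality [Se] gives $\|S\diamond G(t)\|_p\le C\sqrt p\,\|G\|_{L^p(\Omega;L^2(0,1;\gamma(H,X)))}$.
- If $\|G\|\le\rho$, factorization gives a continuous version with $\mathbb E\sup_{t\le h}\|S\diamond G(t)\|^4\le Ch^2\rho^4$ for $h\le1$ [DKZ, Br]; see also [NV20].

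By stopping, we may assume that $I_\beta(G)$ is bounded by a constant. Let $\rho_m=\exp(2^m)$. Write $G=\sum_{m\ge0}G_m$, where $G_0=G\mathbf 1_{\{\|G\|\le\rho_0\}}$ and $G_m=G\mathbf 1_{\{\rho_{m-1}<\|G\|\le\rho_m\}}$. Then $\int_0^1\|G_m\|^2dt\le C2^{-m\beta}$.

Take $n=\lceil\rho_m^8\rceil$ and $p=2^{m+1}$. The first estimate gives
$$\mathbb E\max_{i\le n}\|S\diamond G_m(i/n)\|\le Cn^{1/p}\sqrt p\,2^{-m\beta/2}\le C2^{m(1-\beta)/2}.$$
On $[i/n,(i+1)/n]$, the convolution equals $S(t-i/n)(S\diamond G_m(i/n))$ plus a convolution started at $i/n$. By the second estimate, the supremum of all these local terms has expectation at most $C(n\cdot n^{-2}\rho_m^4)^{1/4}\le C/\rho_m$.

Both bounds are summable in $m$. So $\sum_mS\diamond G_m$ converges uniformly almost surely, and its sum is a continuous version of $S\diamond G$.

**The case $\beta<1$.** Choose $\beta<\alpha'<\alpha<1$. Let $X$ be the completion of the finitely supported sequences in the Hilbert norm
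$$\|a\|^2=\sum_{J\in\mathcal D}|J|^{\alpha-1}|a(J)|^2.$$
The unit vectors have equal finite norms.

They also form a Schauder basis. Indeed, decompose $[0,n]$ into maximal dyadic intervals $I_i$, with distinct lengths $2^i$. For each $j$, at most one dyadic $J$ of length $2^j$ meets both $[0,n]$ and its complement. For that $J$,
$$|J|^{\frac{\alpha-1}2}|a(J\cap[0,n])|\le\sum_{i<j}2^{(j-i)\frac{\alpha-1}2}\,|I_i|^{\frac{\alpha-1}2}|a(I_i)|.$$
Young's convolution inequality now gives $\sup_n\|P_n\|<\infty$. Let $Ae_n=2^ne_n$.

For $N=2^m$ and $1\le k\le N$, put $n_k=N+k-1$. Consider the strategy
$$y_k=e_{n_k},\qquad h_k=2^{-n_k}\mathbf 1_{\{\varepsilon_k=-1\}}.$$
Its duration is at most $2^{1-N}$, and $Z_N=\sum_kz_ke_{n_k}$, where
$$z_k=\varepsilon_k\exp\Big(-\sum_{j=k}^N2^{k-j}\mathbf 1_{\{\varepsilon_j=-1\}}\Big).$$
We have $z_k\le1$ and $\mathbb Ez_k\ge\frac12(1-e^{-1})e^{-1}>\frac1{10}$. Hence $\sum_kz_k>N/20$ with probability at least $1/20$. Since $[N,2N)$ is dyadic, on this event $\|Z_N\|>N^{(1+\alpha)/2}/20$.

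Apply Lemma 6 with $\delta=8^{-N}$, so that $\varrho\le CN2^{-N}$. Multiply the resulting process by $N^{-(1+\alpha')/2}$ and call it $g_m$. Then $I_\beta(g_m)\le CN^{\beta-\alpha'}$. For large $m$,
$$\mathbb P\Big(\max_{t\in F}\|S\diamond g_m(t)\|>N^{(\alpha-\alpha')/2}/60\Big)\ge c_0/40.$$
Lemma 7, applied to $(g_m)_{m\ge m_0}$ with $m_0$ large, gives the required $g$. ∎

## 5. Proof of Theorem 4

Assume $X\ne\{0\}$ and $D=D_1(X)<\infty$, so that $D\ge1$. Our random variables are separably valued, so regular conditional laws exist. In [CV], $\mathcal F_0$ is trivial; inserting a zero first term shows that this makes no difference.

For $x=(x_1,\dots,x_N)\in X^N$, write
$$s(x)=x_1+\dots+x_N,\qquad\operatorname{osc}(x)=\max_{m\le n}\|x_m+\dots+x_n\|.$$
By definition of $D$, on *every* filtered probability space,
$$\mathbb E\|f_N\|\le D\,\mathbb E\int\|s\|\,d\mu.\tag{10}$$

The first lemma transfers Chernoff bounds from the decoupled sum to the original sum.

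**Lemma 9.** *Let the $d_n$ be bounded. Suppose $\int e^{a\|s\|}d\mu\le e^b$ almost surely, for constants $a>0$ and $b$. Then*
$$\mathbb P(\|f_N\|>Dt)\le e^{b-at}\qquad(t>0).$$

*Proof.* Let $E=\{\|f_N\|>Dt\}$. Assume $\mathbb P(E)>0$, and put $\mathbb P'=\mathbb P(\cdot\mid E)$. Its density process is $L_n=\mathbb P(E\mid\mathcal F_n)/\mathbb P(E)$. Set $\rho_n=L_n/L_{n-1}$ on $\{L_{n-1}>0\}$ and $\rho_n=1$ elsewhere. Choose an $\mathcal F_{n-1}\otimes\mathcal B(X)$-measurable function $r_n\ge0$ with
$$\mathbb E\big(\rho_n\mid\mathcal F_{n-1}\vee\sigma(d_n)\big)=r_n(\cdot,d_n).$$

By Bayes' formula, the conditional law of $d_n$ given $\mathcal F_{n-1}$ under $\mathbb P'$ is $\nu_n=r_n\mu_n$. By conditional Jensen, its relative entropy satisfies
$$\operatorname{Ent}(\nu_n|\mu_n)=\int r_n\log r_n\,d\mu_n\le\mathbb E(\rho_n\log\rho_n\mid\mathcal F_{n-1}).$$
Multiply by $L_{n-1}$, take expectations and sum over $n$. Since $\mathbb E(L_0\log L_0)\ge0$, we obtain
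$$\mathbb E'\sum_n\operatorname{Ent}(\nu_n|\mu_n)\le\sum_n\mathbb E\big(L_n\log L_n-L_{n-1}\log L_{n-1}\big)\le\log\frac1{\mathbb P(E)}.$$

At each fixed sample point, $\nu=\nu_1\otimes\dots\otimes\nu_N$ and $\mu$ are product measures. Hence $\operatorname{Ent}(\nu|\mu)=\sum_n\operatorname{Ent}(\nu_n|\mu_n)$. The Gibbs variational inequality gives
$$a\int\|s\|\,d\nu\le\operatorname{Ent}(\nu|\mu)+\log\int e^{a\|s\|}d\mu\le\operatorname{Ent}(\nu|\mu)+b.$$
Now apply (10) under $\mathbb P'$:
$$Dt\le\mathbb E'\|f_N\|\le D\,\mathbb E'\int\|s\|\,d\nu\le\frac Da\Big(\log\frac1{\mathbb P(E)}+b\Big).$$
Rearranging proves the lemma. ∎

The next lemma replaces the exponential moment by a $p$-th moment, using truncation and an iteration of Hoffmann-Jørgensen type.

**Lemma 10.** *Let $p\ge1$, and suppose $\int\operatorname{osc}^p\,d\mu\le1$ almost surely. Then*
$$\mathbb P(f^*>7DR)\le3R^{-p}\qquad(R\ge4).$$

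*Proof.* Stop $f$ when its norm first exceeds $7DR$. This replaces the later $\mu_n$ by the point mass at $0$ and preserves the hypothesis. So it suffices to bound $\mathbb P(\|f_N\|>7DR)$.

Put $\theta=R^{-p}\le\frac14$. Then $\mu(\operatorname{osc}>R)\le\theta$ almost surely. With $q_n=\mu_n(\|\cdot\|>R)$, we get
$$\exp\Big(-\sum_nq_n\Big)\ge\prod_n(1-q_n)\ge1-\theta.$$
Hence $\sum_nq_n\le2\theta$, and taking expectations gives $\mathbb P(d^*>R)\le2\theta$.

Write $x'=x\mathbf 1_{\{\|x\|\le R\}}$ for $x\in X$. Fix a sample point and work under the product measure $\mu$. Let $\tau_0=0$, and let $\tau_{j+1}$ be the first $n>\tau_j$ with $\|x'_{\tau_j+1}+\dots+x'_n\|>R$, if there is one. Let $\ell$ be the number of $j\ge1$ for which $\tau_j$ exists.

For each $m$, consider the event that some sum $x'_{m+1}+\dots+x'_n$ has norm greater than $R$. It is independent of $x_1,\dots,x_m$. It is contained in $\{\operatorname{osc}>R\}$, because no truncation occurs when $\operatorname{osc}\le R$. Conditioning successively on the $\tau_j$ gives $\mu(\ell\ge k)\le\theta^k$.

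Each completed block has sum of norm at most $2R$, and the remaining block has sum of norm at most $R$. Thus $\|\sum_nx_n'\|\le R+2R\ell$. With $a=\log(1/\theta)/(4R)$,
$$\int\exp\Big(a\Big\|\sum_nx_n'\Big\|\Big)d\mu\le\theta^{-1/4}\sum_{k\ge0}\theta^{k/2}\le2\theta^{-1/4}\le\theta^{-3/4}.$$
Apply Lemma 9 to $(d_n')$ with $t=7R$. It gives
$$\mathbb P\Big(\Big\|\sum_nd_n'\Big\|>7DR\Big)\le\theta^{-3/4}\theta^{7/4}=\theta.$$
Adding $\mathbb P(d^*>R)\le2\theta$ finishes the proof. ∎

**Proof of Theorem 4.** We use the standard comparison [KW, Theorem 5.2.1]
$$\mathbb P(d^*>\lambda)\le2\,\mathbb P(\tilde d^*>\lambda).\tag{11}$$
Define
$$\Theta_n^p=\int\operatorname{osc}(x_1,\dots,x_n)^p\,d(\mu_1\otimes\dots\otimes\mu_n).$$
The sequence $(\Theta_n)$ is predictable and nondecreasing, and $\|\Theta_N\|_p\le2\|\tilde f^*\|_p$. By (11), $\mathbb E(d^*)^p\le2\,\mathbb E\Theta_N^p$. We may assume these quantities are finite, so that $f^*\in L^p$.

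Let $\delta=1/(126D)$ and $\lambda>0$. Let $\sigma$ be the first $n$ with $\|f_n\|>\lambda$. Under $\mathbb P(\cdot\mid\sigma=m)$, the conditional laws of $d_n$ for $n>m$ are still $\mu_n$. Hence the sequence
$$(\delta\lambda)^{-1}d_n\mathbf 1_{\{\Theta_n\le\delta\lambda\}},\qquad n>m,$$
satisfies the hypothesis of Lemma 10 under that measure.

On the event $\{\sigma=m,\ f^*>3\lambda,\ d^*\le\lambda,\ \Theta_N\le\delta\lambda\}$ we have $\|f_m\|\le2\lambda$. So some partial sum of this sequence has norm greater than $1/\delta=7D\cdot18$. Lemma 10 with $R=18$, summed over $m$, yields
$$\mathbb P(f^*>3\lambda)\le3\cdot18^{-p}\,\mathbb P(f^*>\lambda)+\mathbb P(d^*>\lambda)+\mathbb P(\Theta_N>\delta\lambda).$$
Integrate against $p\lambda^{p-1}d\lambda$ and use $3\cdot18^{-p}\le\frac123^{-p}$. This gives
$$\tfrac12\,3^{-p}\,\mathbb E(f^*)^p\le\big(2+(126D)^p\big)\,\mathbb E\Theta_N^p.$$
Therefore $\|f^*\|_p\le768D\|\Theta_N\|_p\le1536D\|\tilde f^*\|_p$, which is the first assertion.

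For the second, use the filtration $\mathcal G_n=\mathcal F_n\vee\sigma(\tilde d_1,\dots,\tilde d_n)$. Given $\mathcal G_{n-1}$, the pair $(d_n,\tilde d_n)$ has law $\mu_n\otimes\mu_n$. So a decoupled version of $f-\tilde f$ is the difference $\tilde f'-\tilde f''$ of two conditionally independent copies of $\tilde f$. Its increments are conditionally independent and symmetric. By the first assertion and Lévy's inequality,
$$\|f_N-\tilde f_N\|_p\le1536D\cdot2\,\|\tilde f_N'-\tilde f_N''\|_p\le6144D\,\|\tilde f_N\|_p.$$
The triangle inequality gives $D_p(X)\le6145D$. ∎

**Remark.** Cox and Veraar posed their problem for quasi-Banach spaces too, and the proof covers them. By the Aoki–Rolewicz theorem, assume $\|\cdot\|^r$ is subadditive for some $0<r\le1$. Up to the use of Lévy's inequality, the argument needs only subadditivity and rescaling. Run it with $\|\cdot\|^r$, $D_r(X)^r$ and $p/r$ in place of $\|\cdot\|$, $D$ and $p$. Then use the quasi-Banach Lévy inequality [CV, §2], which costs an extra factor $2^{1/r-1}$. The result is $\sup_{p\ge r}D_p(X)\le C_rD_r(X)$.

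**Proof of Corollary 5.** (i) By density [NVW], it suffices to treat a finite-rank adapted step process $G$. Take a partition $(t_n)$ refining the one that defines $G$, and put $d_n=\int_{t_{n-1}}^{t_n}G\,dW_H$.

Under $\mu$, the coordinates are independent centred Gaussian vectors. Their sum $s$ has $L^2$-norm $\|G\|_\gamma$ and weak standard deviation at most $\|G\|_{\rm op}$. Gaussian concentration [LT, §3.1] gives
$$\Big(\int\|s\|^pd\mu\Big)^{1/p}\le\|G\|_\gamma+C\sqrt p\,\|G\|_{\rm op}.$$
Lévy's inequality gives $\|\tilde f^*\|_p\le2\|\tilde f_N\|_p$. Theorem 4 now proves (i) for the maximum over the partition. Let the mesh tend to zero.

(ii) The proof of [VW, Theorem 4.2] provides the UMD space $Y=\gamma(L^2(\mathbb R),X)$ and a constant $C=C(A,X)$ with the following property. For each $G$ there is a $Y$-valued adapted integrand $\widehat G$ such that, almost surely,
$$\|\widehat G\|_\gamma\le C\|G\|_\gamma,\qquad\sup_{t\ge0}\|S\diamond G(t)\|\le C\sup_{t\ge0}\Big\|\int_0^t\widehat G\,dW_H\Big\|_Y.$$
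Part (i), applied in $Y$, gives the moment bound.

Finally, suppose $\|G\|_\gamma\le\sigma$, and put $U=\sup_t\|S\diamond G(t)\|$. Since $n!\ge(n/e)^n$,
$$\mathbb E\exp\Big(\frac{U^2}{4eK^2\sigma^2}\Big)\le\sum_{n\ge0}\frac{(2n)^n}{(4e)^n\,n!}\le\sum_{n\ge0}2^{-n}=2.$$
Markov's inequality gives the tail bound. ∎
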